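# Optimal anisotropic Wasserstein bounds in the CLT, and a Hungarian approximation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the fourth-moment Wasserstein bounds of Fang–Su–Wang–Wang and of Ruan to a bound that is optimal, up to a universal constant, for every covariance operator and every sample size. For bounded summands we construct a Gaussian coupling that controls high moments of the error in all directions at once, with no dependence on the dimension. As a consequence, the empirical process of any distribution on $\mathbb R^m$ is within $O(n^{-1/2}\log^{m+1}n)$ of a Brownian bridge in the supremum norm.

## 1. Results

Let $\xi_1,\dots,\xi_n$ be independent, centered, square-integrable vectors in $\mathbb R^d$ or in a separable Hilbert space. Put
$$S=\sum_i\xi_i,\qquad \Sigma=\operatorname{Cov}(S),\qquad G\sim N(0,\Sigma),\qquad \mathcal W_2=\mathcal W_2(\mathcal L(S),\mathcal L(G)).$$
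The usual normalization is $\xi_i=X_i/\sqrt n$. We discard the kernel of $\Sigma$ and use coordinates in an eigenbasis, with eigenvalues $\lambda_j>0$. Let $(\xi_i')$ be an independent copy of $(\xi_i)$, and set
$$\Delta_i=\xi_i'-\xi_i,\qquad q_{jk}=\sum_i\mathbb E\,\Delta_{ij}^2\Delta_{ik}^2,\qquad \varepsilon_j=\frac1{\lambda_j}\sum_kq_{jk}.$$
The letters $c,C$ denote positive universal constants.

### 1.1 The best previous bounds

Improving on Zhai [Zh], Eldan–Mikulincer–Zhai [EMZ] and Bonis [Bo], Fang, Su, Wang and Wang [FSWW, Theorem 2.1] proved
$$\mathcal W_2^2\le 2\sum_j\min\{\lambda_j,\varepsilon_j\}.\tag{1}$$
They conjectured that one coupling achieves this bound coordinate by coordinate. Ruan [Ru] proved the conjecture, in the form $\mathbb E(S_j-G_j)^2\le\min\{2\lambda_j,C_0\varepsilon_j\}$, with announced constant $C_0=197/108$. His key estimate [Ru, Theorem 2.1], applied to the vectors $\Sigma^{-1/4}\xi_i$, reads
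$$\mathcal W_2^2\le C_0\sum_{j,k}\frac{q_{jk}}{\sqrt{\lambda_j\lambda_k}}.\tag{2}$$
This is the strongest earlier fourth-moment bound that I know.

### 1.2 An optimal fourth-moment bound

Define
$$\omega(a,b)=\frac{1+\frac12|\log(a/b)|}{\max(a,b)}.$$

**Theorem 1.** For every set $J$ of coordinates,
$$\mathcal W_2^2\le\frac78\sum_{j,k\in J}\omega(\lambda_j,\lambda_k)\,q_{jk}+2\sum_{j\notin J}\lambda_j .$$

With $x=\frac12|\log(a/b)|$ we have
$$\omega(a,b)=\frac{(1+x)e^{-x}}{\sqrt{ab}}\le\frac1{\sqrt{ab}}\le\frac12\Big(\frac1a+\frac1b\Big).\tag{3}$$
So Theorem 1 implies both (1) and (2), with a smaller fourth-moment constant. The main gain is the factor $(1+x)e^{-x}$. It decouples different scales of the spectrum, and this makes the bound sharp.

Let $P_\ell$, $\ell\in\mathbb Z$, project onto the band of coordinates with $2^\ell\le\lambda_j<2^{\ell+1}$. Put $\tau_\ell=\operatorname{tr}(P_\ell\Sigma)$ and $\mu_\ell=\sum_i\mathbb E|P_\ell\xi_i|^4$. By Cauchy–Schwarz, $\mu_\ell\ge\tau_\ell^2/n$.

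**Theorem 2.**

(a) We always have $\displaystyle \mathcal W_2^2\le C\sum_\ell\min\{\tau_\ell,2^{-\ell}\mu_\ell\}$.

(b) Fix any $n$, any $\Sigma$, and any finite numbers $m_\ell\ge\tau_\ell^2/n$ indexed by the nonempty bands. There are i.i.d. summands with $\operatorname{Cov}(S)=\Sigma$ and $m_\ell\le\mu_\ell\le2m_\ell$ for which $\mathcal W_2^2\ge c\sum_\ell\min\{\tau_\ell,2^{-\ell}\mu_\ell\}$.

(c) Fix $n$, $\kappa\ge1$ and a summable sequence $\lambda_1\ge\lambda_2\ge\cdots$. Let $\xi_i=X_i/\sqrt n$, where the $X_i$ are i.i.d. and centered, with covariance $\operatorname{diag}(\lambda_j)$ and $\mathbb EX_{1j}^4\le\kappa\lambda_j^2$. The supremum over all such laws satisfies, with universal constants,
$$\sup\mathcal W_2^2\asymp\sum_j\lambda_j\min\{1,\kappa j/n\}.$$

Thus, in infinite dimension, $\mathcal W_2=O(n^{-1/2})$ holds uniformly over the class in (c) if and only if $\sum_jj\lambda_j<\infty$.

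For the Brownian spectrum $\lambda_j=j^{-2}$ and fixed $\kappa$, the bounds compare as follows.

| Bound | Order of $\mathcal W_2^2$ |
|---|---|
| (1) | $n^{-1/2}$ |
| (2), after the best truncation of coordinates | $(\log n)^2/n$ |
| Theorem 1 (sharp) | $(\log n)/n$ |

**Corollary 3.** In $\mathbb R^d$:

(a) Some coupling satisfies $\mathbb E(S_j-G_j)^2\le\min\{2\lambda_j,\frac78\varepsilon_j\}$ for all $j$.

(b) If $|\xi_i|\le\beta$ for all $i$, some coupling satisfies $\mathbb E(S-G)(S-G)^\top\preceq7\beta^2I$.

### 1.3 High moments in every direction

When $|\xi_i|\le\beta$, (1) gives $\mathcal W_2\le4\beta\sqrt d$, and Ruan's theorem controls the second moment of each coordinate. Neither gives a logarithmic bound on the maximum of many coordinates. Zaitsev's exponential bounds [Za] lose powers of $d$. Yurinskii-type Gaussian couplings lose a power of $n$; see the survey in [CMU]. The related problem of approximating probabilities of rectangles is treated in [CCKK].

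**Theorem 4.** Suppose $\xi_i\in\mathbb R^d$ and $|\xi_i|\le\beta$. Let $L\ge\max\{1,\log(\|\Sigma\|_{\rm op}/\beta^2)\}$. There is a coupling such that, for all unit vectors $\theta$ and all $p\ge2$,
$$\|\langle\theta,S-G\rangle\|_p\le C\beta\sqrt p\,\Big(\sqrt L+\frac p{\sqrt L}\Big).$$

For $L=p$ the bound is $Cp\beta$, and this order is optimal. Indeed, if $S$ is a sum of $n$ random signs, every coupling has $\|S-G\|_p\ge c\sqrt{np}-n$. This is of order $p$ when $n$ is a small multiple of $p$.

Since $\|\Sigma\|_{\rm op}\le n\beta^2$, for $t\ge0$ and $M\ge1$ we may take $p=L=2+t+\log(nM)$. Markov's inequality then gives, for any $\theta_1,\dots,\theta_M$ in the unit ball,
$$\mathbb P\Big(\max_{a\le M}|\langle\theta_a,S-G\rangle|>C\beta\,\big(2+t+\log(nM)\big)\Big)\le e^{-t}.\tag{4}$$

### 1.4 The multivariate empirical process

Let $F_n$ be the empirical distribution function of $n$ i.i.d. points with distribution function $F$ on $\mathbb R^m$. Let $B_F$ be the centered Gaussian process with covariance $F(x\wedge y)-F(x)F(y)$.

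Komlós, Major and Tusnády [KMT] approximated $\sqrt n(F_n-F)$ by $B_F$ at rate $n^{-1/2}\log n$ when $m=1$. Tusnády [Tu] obtained $n^{-1/2}\log^2n$ for the uniform law on the square. For $m\ge3$, the best published rates I know are, up to logarithms, $n^{-1/(2m)}$ for the uniform law (Massart [Ma]) and $n^{-1/6}$ for general $F$ (Dedecker–Merlevède–Rio [DMR]). Beck [Be] gave logarithmic lower bounds, and Castelle [Ca] conjectured the rate $n^{-1/2}(\log n)^{(m+1)/2}$.

**Theorem 5.** For every $F$ on $\mathbb R^m$, $n\ge2$ and $t\ge0$, there is a coupling with
$$\mathbb P\Big(\sup_x\big|\sqrt n(F_n-F)(x)-B_F(x)\big|>\frac{C_m(\log n)^m(t+\log n)}{\sqrt n}\Big)\le e^{-t},$$
where $C_m$ depends only on $m$.

This gives the optimal power $n^{-1/2}$ in every dimension. It does not reach the conjectured power of the logarithm. The couplings in Theorems 4 and 5 depend on $L$ and $t$ respectively.

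### 1.5 Methods and credit

Theorem 1 uses the martingale property of the Föllmer drift [Le, EMZ, FSWW, Ru], Bonis's Hermite expansion [Bo], and Bessel's inequality as in [FSWW]. The new step is to pass through relative entropy. The entropy can be computed along any path of noise covariances, and we choose a path adapted to $\Sigma$.

Theorem 4 builds on transport bounds from Stein kernels [LNP]. The new ingredient is an explicit Stein kernel for a slightly smoothed bounded sum. We combine it with a velocity field given by a Lyapunov equation, as in Bures–Wasserstein geometry [BJL]. The dyadic factorization used for Theorem 5 is familiar from discrepancy theory [MNT].

## 2. Proof of Theorem 1

It suffices to treat $\mathbb R^d$ with $J=\{1,\dots,d\}$. For a general finite $J$, apply that case to the coordinates in $J$ and take the remaining Gaussian coordinates independent of everything else. This costs $2\sum_{j\notin J}\lambda_j$. An infinite $J$ is an increasing limit of finite ones.

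### 2.1 From transport to entropy

Let $A=\operatorname{diag}(a_j)\succ0$, and let $N\sim N(0,A)$ be independent of the summands and their copies. Put $V=S+N$ and
$$H(A)=\mathrm{KL}\big(\mathcal L(V)\,\|\,N(0,\Sigma+A)\big),\qquad 
\mathcal I_j(A)=\mathbb E\Big(\mathbb E\Big[S_j-\frac{\lambda_j}{a_j}N_j\,\Big|\,V\Big]\Big)^2 .$$
Write $h$ for differential entropy. Then $H(A)=h(N(0,\Sigma+A))-h(V)$ and $h(V)\ge h(N)$. Hence $0\le H(A)\le\frac12\sum_j\log(1+\lambda_j/a_j)$, which tends to $0$ as $\min_ja_j\to\infty$.

Let $\rho$ be the density of $V$. De Bruijn's identity (see [PV] for the vector form) states that $\partial h(V)/\partial a_j=\frac12\mathbb E(\partial_j\log\rho(V))^2$. Also,
$$\partial_j\log\rho(V)=-\mathbb E[N_j\mid V]/a_j,\qquad \mathbb E[V_j\,\partial_j\log\rho(V)]=-1.$$
Therefore
$$\frac{\partial H}{\partial a_j}=-\frac12\,\mathbb E\Big(\partial_j\log\rho(V)+\frac{V_j}{\lambda_j+a_j}\Big)^2=-\frac{\mathcal I_j(A)}{2(\lambda_j+a_j)^2}.\tag{5}$$

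**Lemma 6.** $\displaystyle\mathcal W_2^2\le4\int_0^\infty H(sI)\,ds$.

*Proof.* Identity (6) below is essentially [Ru, Proposition 3.1]. We include a short proof.

Let $B$ be a standard Brownian motion independent of $S$. Let $Y_t=tS+B_t$, with natural filtration $\mathcal F_t$. The bridge $(Y_r-\frac rtY_t)_{r\le t}$ is independent of $(S,Y_t)$, so $m_t:=\mathbb E[S\mid\mathcal F_t]=\mathbb E[S\mid Y_t]$.

By Lévy's characterization, the innovation process $\widetilde B_t=Y_t-\int_0^tm_r\,dr$ is a standard Brownian motion. Hence
$$G=\int_0^\infty\Sigma(I+t\Sigma)^{-1}d\widetilde B_t$$
has law $N(0,\Sigma)$. The process
$$v_t=(I+t\Sigma)m_t-\Sigma Y_t=\mathbb E[S-\Sigma B_t\mid\mathcal F_t]$$
is a martingale, and $\mathbb Ev_{t,j}^2=\mathcal I_j(t^{-1}I)\le\lambda_j+t\lambda_j^2$. The product rule gives
$$d\Big(\frac{\lambda_jY_{t,j}}{1+t\lambda_j}\Big)=\frac{\lambda_j}{1+t\lambda_j}\,d\widetilde B_{t,j}+\frac{\lambda_jv_{t,j}}{(1+t\lambda_j)^2}\,dt .$$
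Integrating over $(0,\infty)$, with convergence in $L^2$, we get
$$S_j-G_j=\int_0^\infty\frac{\lambda_jv_{t,j}}{(1+t\lambda_j)^2}\,dt.$$
Since $\mathbb E\,v_{t,j}v_{r,j}=\mathbb Ev_{t,j}^2$ for $r\ge t$,
$$\mathbb E(S_j-G_j)^2=2\int_0^\infty\frac{\lambda_j\,\mathbb Ev_{t,j}^2}{(1+t\lambda_j)^3}\,dt=2\int_0^\infty\frac{\lambda_js\,\mathcal I_j(sI)}{(\lambda_j+s)^3}\,ds.\tag{6}$$
On the other hand, (5) and Tonelli's theorem give
$$\int_0^\infty H(sI)\,ds=\frac12\sum_j\int_0^\infty\frac{s\,\mathcal I_j(sI)}{(\lambda_j+s)^2}\,ds.$$
The lemma follows because $\lambda_j/(\lambda_j+s)\le1$. ∎

### 2.2 A score bound

Put
$$\psi(b)=(1-e^{-b})^2+e^{-2b}\sum_{r\ge1}\frac{b^{2r}}{(2r+1)!}.$$
Integrating term by term,
$$\int_0^\infty\frac{\psi(b)}{b^2}\,db=2\log2+\sum_{r\ge1}\frac{2^{1-2r}}{(2r-1)(2r)(2r+1)}\le2\log2+\frac19<\frac32.\tag{7}$$

**Lemma 7.** Suppose $A\succeq u\Sigma$ with $u>0$, and let $b_i=\frac14\Delta_i^\top A^{-1}\Delta_i$. Then
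$$\mathcal I_j(A)\le\sum_i\mathbb E\,\Delta_{ij}^2\Big(b_i+\frac{\psi(b_i)}{2u}\Big).$$

*Proof.* Let $Z=A^{-1/2}N$ and $h_i=\frac12A^{-1/2}\Delta_i$, so that $|h_i|^2=b_i$. Let $\mathcal E_i=\exp(\langle h_i,Z\rangle-b_i/2)$. For bounded $f$, a Gaussian shift gives
$$\mathbb E[\Delta_{ij}e^{-b_i}\mathcal E_if(V)]=\mathbb E[\Delta_{ij}e^{-b_i}f(V+\Delta_i/2)]=0.$$
The last equality holds because exchanging $\xi_i$ and $\xi_i'$ fixes $V+\Delta_i/2$ and changes the sign of $\Delta_i$.

Also $\mathbb E[\sum_i\Delta_{ij}\mid V]=-\mathbb E[S_j\mid V]$. Therefore $\mathcal I_j(A)=\mathbb E(\mathbb E[R\mid V])^2\le\mathbb ER^2$, where
$$R=\sum_i\Delta_{ij}(e^{-b_i}\mathcal E_i-1)-\frac{\lambda_j}{a_j}N_j .$$
We split $\mathbb ER^2=\mathbb E\operatorname{Var}(R\mid Z)+\mathbb E(\mathbb E[R\mid Z])^2$.

Given $Z$, the summands are independent. Given $\Delta_i$, the variable $\mathcal E_i$ has mean $1$ and second moment $e^{b_i}$. Hence
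$$\mathbb E\operatorname{Var}(R\mid Z)\le\sum_i\mathbb E\,\Delta_{ij}^2(e^{-b_i}\mathcal E_i-1)^2=\sum_i\mathbb E\,\Delta_{ij}^2(1-e^{-b_i})\le\sum_i\mathbb E\,\Delta_{ij}^2b_i.$$

Since $\sum_i\mathbb E\Delta_i\Delta_i^\top=2\Sigma$,
$$\mathbb E[R\mid Z]=\sum_i\mathbb E\big[\Delta_{ij}\big(e^{-b_i}\mathcal E_i-1-\langle h_i,Z\rangle\big)\,\big|\,Z\big].$$
Expand $\mathcal E_i=\sum_k\langle h_i^{\otimes k},\mathrm{He}_k(Z)\rangle/k!$ in Hermite tensors. The even degrees vanish because $\Delta_i$ is symmetric. By orthogonality,
$$\mathbb E(\mathbb E[R\mid Z])^2=\Big|\sum_i\mathbb E\,\Delta_{ij}(e^{-b_i}-1)h_i\Big|^2+\sum_{k=3,5,\dots}\frac1{k!}\Big|\sum_i\mathbb E\,\Delta_{ij}e^{-b_i}h_i^{\otimes k}\Big|^2,\tag{8}$$
where tensors carry the Hilbert–Schmidt norm.

We have $\sum_i\mathbb Eh_ih_i^\top=\frac12A^{-1/2}\Sigma A^{-1/2}\preceq I/(2u)$. So for random tensors $U_i$, Cauchy–Schwarz applied to each entry gives the Bessel inequality
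$$\Big|\sum_i\mathbb E\,U_i\otimes h_i\Big|^2\le\frac1{2u}\sum_i\mathbb E|U_i|^2.$$
Applying this to each term bounds (8) by $\frac1{2u}\sum_i\mathbb E\,\Delta_{ij}^2\psi(b_i)$. ∎

### 2.3 Choosing the path

Fix $s>0$ and integrate (5) along the path
$$u\mapsto A_{s,u}=\operatorname{diag}\big(\max(s,u\lambda_j)\big),\qquad 0\le u<\infty.$$
It starts at $sI$, and its $j$th entry moves only when $u\lambda_j>s$. Thus
$$H(sI)=\frac12\sum_j\int_{s/\lambda_j}^\infty\frac{\mathcal I_j(A_{s,u})}{\lambda_j(1+u)^2}\,du.$$
Insert this in Lemma 6 and substitute $s=ur$:
$$\mathcal W_2^2\le2\sum_j\frac1{\lambda_j}\int_0^{\lambda_j}\!\int_0^\infty\frac{u\,\mathcal I_j(A_{ur,u})}{(1+u)^2}\,du\,dr.$$
Lemma 7 applies to $A_{ur,u}\succeq u\Sigma$, with
$$b_i=\frac{\alpha_i(r)}{4u},\qquad\alpha_i(r)=\sum_k\frac{\Delta_{ik}^2}{\max(r,\lambda_k)}.$$
By (7), for every $\alpha\ge0$,
$$\int_0^\infty\frac u{(1+u)^2}\Big(\frac\alpha{4u}+\frac{\psi(\alpha/4u)}{2u}\Big)du\le\frac\alpha4+\frac\alpha8\int_0^\infty\frac{\psi(b)}{b^2}\,db\le\frac{7\alpha}{16}.$$
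Consequently
$$\mathcal W_2^2\le\frac78\sum_{j,k}\frac{q_{jk}}{\lambda_j}\int_0^{\lambda_j}\frac{dr}{\max(r,\lambda_k)}=\frac78\sum_{j,k}q_{jk}\,\frac{1+\log_+(\lambda_j/\lambda_k)}{\max(\lambda_j,\lambda_k)}.$$
Since $q_{jk}=q_{kj}$, symmetrizing in $j$ and $k$ proves Theorem 1. ∎

## 3. Proofs of Theorem 2 and Corollary 3

**Theorem 2(a).** By Cauchy–Schwarz, the sum of $q_{jk}$ over $j$ in band $\ell$ and $k$ in band $\ell'$ is at most $16\sqrt{\mu_\ell\mu_{\ell'}}$. For such $j,k$,
$$\omega(\lambda_j,\lambda_k)\le C\,2^{-(\ell+\ell')/2}\,g(\ell-\ell'),\qquad g(r)=(1+|r|)2^{-|r|/2}.$$
Let $J$ be the union of the bands with $2^{-\ell}\mu_\ell\le\tau_\ell$. Since $g$ is summable on $\mathbb Z$, Young's inequality bounds the first term in Theorem 1 by $C\sum2^{-\ell}\mu_\ell$, summed over these bands. Each other band contributes $2\tau_\ell$.

**Theorem 2(b).** We use the elementary bound
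$$\mathbb E\operatorname{dist}(Z,a\mathbb Z)^2\ge c\min(1,a^2),\qquad Z\sim N(0,1),\ a>0.\tag{9}$$
It holds because the distance is at least $\min(1,a)/4$ on a subset of $[-1,1]$ whose length is bounded below.

Let band $\ell$ contain $d_\ell$ coordinates, and put $\pi_\ell=\tau_\ell^2/(nm_\ell)\le1$. For $j$ in this band put $a_j^2=\lambda_jd_\ell/(n\pi_\ell)$. Let $P_\ell\xi_1$ take each value $\pm a_je_j$ with probability $\pi_\ell/(2d_\ell)$, and let it be $0$ otherwise. Take different bands independent.

Then $\operatorname{Cov}(S)=\Sigma$, and
$$\mu_\ell=m_\ell\,\frac{d_\ell\sum_{j\text{ in band }\ell}\lambda_j^2}{\tau_\ell^2}\in[m_\ell,2m_\ell].$$
Since $S_j\in a_j\mathbb Z$, (9) shows that every coupling has
$$\mathbb E|P_\ell(S-G)|^2\ge c\sum_{j\text{ in band }\ell}\min(\lambda_j,a_j^2)=c\min\{\tau_\ell,\,m_\ell d_\ell/\tau_\ell\}.$$
Now use $d_\ell/\tau_\ell\ge2^{-\ell-1}$ and sum over $\ell$.

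**Theorem 2(c).** For the upper bound, apply (a) to the coordinates $j\le n/\kappa$ and couple the others independently. For the projected vectors, Cauchy–Schwarz gives $\mu_\ell\le\kappa\tau_\ell^2/n$. Moreover,
$$\sum_\ell2^{-\ell}\tau_\ell^2\le2\sum_{j,k\le n/\kappa}\min(\lambda_j,\lambda_k)\le4\sum_{j\le n/\kappa}j\lambda_j.$$
The other coordinates cost $2\sum_{j>n/\kappa}\lambda_j$.

For the lower bound, pad a finite sequence $(\lambda_j)$ with zeros. Put $X_{1j}=\sqrt{\lambda_j}\,Y_j$, where the blocks $(Y_j)_{2^r\le j<2^{r+1}}$, $r\ge0$, are independent. Block $r$ is zero with probability $1-1/\kappa$. Otherwise it is $\sqrt\kappa$ times a uniformly chosen row of a Hadamard matrix of order $2^r$, with an independent random sign.

Then $\mathbb EY_jY_k=\mathbf 1_{j=k}$ and $\mathbb EY_j^4=\kappa$. The normalized sum of $n$ copies of block $r$ lies in an orthogonal image of the lattice $\sqrt{\kappa2^r/n}\,\mathbb Z^{2^r}$. By (9), in every coupling this block costs at least
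$$c\,\lambda_{2^{r+1}-1}\,2^r\min\{1,\kappa2^r/n\}.$$
Up to a constant, this dominates the sum of $\lambda_j\min\{1,\kappa j/n\}$ over block $r+1$. For $r=0$ it also dominates the term $j=1$. Summing over $r$ finishes the proof. ∎

**Corollary 3.** As the coupling varies, the matrices $\mathbb E(S-G)(S-G)^\top$ form a compact convex set. By the separation theorem and continuity, it suffices to prove each claim after taking the trace against a positive definite weight matrix, diagonal in case (a). The coupling may then depend on the weight.

(a) Given weights $w_j>0$, apply Theorem 1 and (3) to the vectors $(\sqrt{w_j}\,\xi_{ij})_j$, with $J=\{j:\frac78\varepsilon_j\le2\lambda_j\}$. The claim follows from
$$\sum_{j,k\in J}q_{jk}\sqrt{\frac{w_jw_k}{\lambda_j\lambda_k}}\le\sum_{j,k\in J}\frac{q_{jk}}2\Big(\frac{w_j}{\lambda_j}+\frac{w_k}{\lambda_k}\Big)\le\sum_{j\in J}w_j\varepsilon_j.$$

(b) Given $W\succ0$, put $D=W^{1/2}(W^{1/2}\Sigma W^{1/2})^{-1/2}W^{1/2}$, so that $D\Sigma D=W$. Theorem 1 and (3), applied to $W^{1/2}\xi_i$, give a coupling with
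$$\mathbb E|W^{1/2}(S-G)|^2\le\frac78\sum_i\mathbb E\langle\Delta_i,D\Delta_i\rangle^2\le\frac72\beta^2\sum_i\mathbb E|D\Delta_i|^2=7\beta^2\operatorname{tr}W.\qquad∎$$

## 4. Proof of Theorem 4

### 4.1 An exact trapezoid rule

The next lemma replaces an average over a segment by bounded weights at its two endpoints. The even part of the weight is constant up to an exponentially small error.

**Lemma 8.** For $r\ge1$ there is a function $w_r:\mathbb R\to[-1,3]$, jointly Borel in $(r,y)$, with the following properties.

1. $|w_r(y)+w_r(-y)-2|\le e^{-r^2}$ for all $y$.
2. For $Y\sim N(0,r^2)$ and bounded measurable $g$,
$$2\,\mathbb E\int_0^1g(Y+t)\,dt=\mathbb E[w_r(Y)g(Y)]+\mathbb E[w_r(-Y)g(Y+1)].$$

*Proof.* Let $\varphi$ be the density of $Y$. For $y\ge0$ put
$$Q(y)=\int_y^\infty\varphi-\sum_{k\ge1}\varphi(y+k).$$
Since $\varphi$ decreases on $[0,\infty)$, we have $0\le Q(y)\le\varphi(y)$.

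Put $\vartheta(y)=\sum_{k\in\mathbb Z}\varphi(y+k)-1$. By Poisson summation,
$$\vartheta(y)=2\sum_{k\ge1}e^{-2\pi^2r^2k^2}\cos(2\pi ky).$$
On $(0,1)$ we have $1/\varphi\le5r$, and so $|\vartheta|/\varphi\le15re^{-2\pi^2r^2}\le e^{-r^2}$ there.

Set $w_r(0)=1$, and for $y>0$ define
$$w_r(y)=2-\frac{2Q(y)+\vartheta(y)\mathbf 1_{y<1}}{\varphi(y)},\qquad w_r(-y)=\frac{2Q(y)}{\varphi(y)}.$$
The stated range and property 1 follow at once.

Comparing densities, property 2 follows from the identity
$$w_r(z)\varphi(z)+w_r(1-z)\varphi(1-z)=2\int_{z-1}^z\varphi,\qquad z\notin\{0,1\}.$$
Both sides are invariant under $z\mapsto1-z$, so it suffices to check $z>0$.

For $z>1$ the left side is $2[\varphi(z)-Q(z)+Q(z-1)]$, which telescopes to the right side. For $0<z<1$ we have
$$\varphi(z)-Q(z)=\sum_{k\ge0}\varphi(z+k)-\int_z^\infty\varphi,$$
$$\varphi(1-z)-Q(1-z)=\sum_{k\le-1}\varphi(z+k)-\int_{-\infty}^{z-1}\varphi.$$
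These add up to $\vartheta(z)+\int_{z-1}^z\varphi$. Since $\vartheta(1-z)=\vartheta(z)$, the identity follows. ∎

### 4.2 A Stein kernel for the smoothed sum

Put $\sigma=2\beta\sqrt L$. Let $N\sim N(0,\sigma^2I)$ be independent of $(\xi_i,\xi_i')_i$. Set
$$V=S+N,\qquad\Gamma=\Sigma+\sigma^2I=\operatorname{diag}(\gamma_j).$$
If $\Delta_i\ne0$, let $r_i=\sigma/|\Delta_i|\ge\sqrt L$ and $Y_i=\langle N,\Delta_i\rangle/|\Delta_i|^2$, and define
$$\zeta_i=w_{r_i}(Y_i),\qquad\bar\zeta_i=w_{r_i}(-Y_i).$$
If $\Delta_i=0$, let $\zeta_i=\bar\zeta_i=1$. Finally let $T=\frac12\sum_i\zeta_i\Delta_i\Delta_i^\top$.

**Lemma 9.** For $f\in C_c^\infty(\mathbb R^d)$,
$$\mathbb E[Vf(V)]=\mathbb E[(\Gamma+T-\Sigma)\nabla f(V)].$$
Moreover, $D:=\mathbb E[T\mid N]-\Sigma$ satisfies $\|D\|_{\rm op}\le\beta^2$.

*Proof.* Exchanging $\xi_i$ and $\xi_i'$ sends $(V,\Delta_i,\zeta_i)$ to $(V+\Delta_i,-\Delta_i,\bar\zeta_i)$. Hence
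$$\mathbb E[\xi_if(V)]=\tfrac12\mathbb E\big[\Delta_i(f(V+\Delta_i)-f(V))\big]=\tfrac12\mathbb E\Big[\Delta_i\Delta_i^\top\int_0^1\nabla f(V+t\Delta_i)\,dt\Big].$$
Condition on all the summands, their copies, and the component of $N$ orthogonal to $\Delta_i$. The remaining component is $Y_i\Delta_i$, with $Y_i\sim N(0,r_i^2)$. By Lemma 8 and then the exchange, the last expression equals
$$\tfrac14\mathbb E\big[\Delta_i\Delta_i^\top\big(\zeta_i\nabla f(V)+\bar\zeta_i\nabla f(V+\Delta_i)\big)\big]=\tfrac12\mathbb E[\zeta_i\Delta_i\Delta_i^\top\nabla f(V)].$$
Sum over $i$ and add $\mathbb E[Nf(V)]=\sigma^2\,\mathbb E\nabla f(V)$. This proves the first claim.

The exchange also preserves the conditional law given $N$. So
$$D=\tfrac14\sum_i\mathbb E\big[(\zeta_i+\bar\zeta_i-2)\Delta_i\Delta_i^\top\,\big|\,N\big].$$
By property 1, $-e^{-L}\Sigma\preceq D\preceq e^{-L}\Sigma$. The assumption on $L$ gives $e^{-L}\|\Sigma\|_{\rm op}\le\beta^2$. ∎

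### 4.3 From a Stein kernel to a coupling

**Lemma 10.** Let $V$ be square-integrable and let $\Gamma\succ0$ be deterministic. Let $M$ and $K$ be bounded random matrices such that $K\Gamma+\Gamma K^\top=2M$ and
$$\mathbb E[Vf(V)]=\mathbb E[(\Gamma+M)\nabla f(V)]\qquad\text{for all }f\in C_c^\infty.$$
Then there is a coupling of $V$ with $G'\sim N(0,\Gamma)$ such that, for all $\theta$ and all $p\ge2$,
$$\|\langle\theta,V-G'\rangle\|_p\le\sqrt p\,\big\||\Gamma^{1/2}K^\top\theta|\big\|_p.$$

*Proof.* Let $Z\sim N(0,\Gamma)$ be independent of $(V,K)$. Put $V_t=V\cos t+Z\sin t$ for $0\le t\le\pi/2$. For $f\in C_c^\infty$, the hypothesis and Gaussian integration by parts give
$$\frac d{dt}\mathbb Ef(V_t)=-\sin t\cos t\;\mathbb E\operatorname{tr}\big(M\nabla^2f(V_t)\big)=-\cos t\;\mathbb E\langle KZ,\nabla f(V_t)\rangle.$$
The second equality uses that $M$ is the symmetric part of $K\Gamma$. So the laws of $V_t$ solve the continuity equation with velocity
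$$b_t(x)=-\cos t\;\mathbb E[KZ\mid V_t=x].$$

We now use the superposition principle [AGS, Theorem 8.2.1]. It states that if a weakly continuous curve of probability measures $\nu_t$ solves the continuity equation with $\iint|b_t|^2\,d\nu_t\,dt<\infty$, then there is a random absolutely continuous path with $X_t\sim\nu_t$ for all $t$ and $\dot X_t=b_t(X_t)$ for almost every $t$.

The hypotheses hold here because $K$ is bounded. Take $(X_0,X_{\pi/2})$ as the coupling. By Minkowski's and Jensen's inequalities,
$$\|\langle\theta,X_0-X_{\pi/2}\rangle\|_p\le\int_0^{\pi/2}\cos t\;\|\langle\theta,KZ\rangle\|_p\,dt=\|\langle\theta,KZ\rangle\|_p.$$
Given $K$, the variable $\langle\theta,KZ\rangle$ is a centered Gaussian with standard deviation $|\Gamma^{1/2}K^\top\theta|$. A standard Gaussian has $L^p$ norm at most $\sqrt p$. ∎

### 4.4 Conclusion

We apply Lemma 10 with $M=T-\Sigma=M_0+D$, where $M_0=T-\mathbb E[T\mid N]$. Take
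$$K=K_0+D\Gamma^{-1},\qquad(K_0)_{jk}=\frac{2(M_0)_{jk}}{\gamma_j+\gamma_k}.$$
Then $K\Gamma+\Gamma K^\top=2M$. For a unit vector $\theta$,
$$\Gamma^{1/2}K^\top\theta=\Gamma^{-1/2}D\theta+\sum_i\Big(\zeta_i\Phi(\Delta_i)-\mathbb E[\zeta_i\Phi(\Delta_i)\mid N]\Big),\tag{10}$$
where
$$\Phi(x)_k=x_k\sum_j\frac{\sqrt{\gamma_k}}{\gamma_j+\gamma_k}\,x_j\theta_j.$$
By Lemma 9, the first term of (10) has norm at most $\beta^2/\sigma$.

To bound $\Phi$, we use the probability measure $\nu(dy)=dy/\cosh(\pi y)$, whose characteristic function is $s\mapsto1/\cosh(s/2)$. It gives
$$\frac{\sqrt{\gamma_k}}{\gamma_j+\gamma_k}=\frac1{2\sqrt{\gamma_j}}\int(\gamma_j/\gamma_k)^{\mathrm iy}\,\nu(dy),$$
and hence
$$\Phi(x)=\frac12\int\big(x^\top\Gamma^{-1/2+\mathrm iy}\theta\big)\,\Gamma^{-\mathrm iy}x\;\nu(dy).$$
The matrices $\Gamma^{\mathrm iy}$ are unitary, so
$$|\Phi(x)|^2\le\frac{|x|^2}4\int\big|x^\top\Gamma^{-1/2+\mathrm iy}\theta\big|^2\,\nu(dy).$$
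We have $|\Delta_i|\le2\beta$, $\Gamma\succeq\sigma^2I$ and $\sum_i\mathbb E\Delta_i\Delta_i^\top\preceq2\Gamma$. Therefore
$$|\Phi(\Delta_i)|\le\frac{2\beta^2}\sigma,\qquad\sum_i\mathbb E|\Phi(\Delta_i)|^2\le2\beta^2.$$

Pinelis's inequality [Pi, Theorem 4.1] implies that independent centered vectors $\eta_i$ in a Hilbert space, with $|\eta_i|\le a$, satisfy
$$\Big\|\,\Big|\sum_i\eta_i\Big|\,\Big\|_p\le C\Big(\sqrt p\,\Big(\sum_i\mathbb E|\eta_i|^2\Big)^{1/2}+pa\Big),\qquad p\ge2.$$
Given $N$, the terms of the sum in (10) are independent and centered, and $|\zeta_i|\le3$. Applying the inequality conditionally on $N$ gives
$$\big\||\Gamma^{1/2}K^\top\theta|\big\|_p\le C\big(\beta\sqrt p+p\beta^2/\sigma\big).$$

Finally, write $G'=G+N'$, with $G\sim N(0,\Sigma)$ and an independent $N'\sim N(0,\sigma^2I)$. Glue the couplings $(S,V)$, $(V,G')$ and $(G',G)$. None of them depends on $\theta$ or $p$. The triangle inequality gives
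$$\|\langle\theta,S-G\rangle\|_p\le2\sigma\sqrt p+C\sqrt p\,\big(\beta\sqrt p+p\beta^2/\sigma\big).$$
Since $\sigma=2\beta\sqrt L$ and $2\sqrt p\le\sqrt L+p/\sqrt L$, Theorem 4 follows. ∎

## 5. Proof of Theorem 5

**Reduction.** Let $F^{(1)},\dots,F^{(m)}$ be the marginals of $F$. By Sklar's theorem, a point with law $F$ can be obtained by applying the marginal quantile functions to a vector $U$ with uniform marginals. This point is $\le x$ exactly when $U\le(F^{(a)}(x_a))_a$.

So we may assume that the sample $U_1,\dots,U_n$ lies in $(0,1]^m$ and has uniform marginals. Then $\mathbb E(B_F(x)-B_F(y))^2\le\|x-y\|_1$, and we take a continuous version of $B_F$.

**On a grid.** Let $k=\lceil\log_2n\rceil$. Let $\mathcal R$ be the family of products of $m$ dyadic intervals $(a2^{-l},(a+1)2^{-l}]\subseteq(0,1]$ with $0\le l\le k$. Each point of $(0,1]^m$ lies in exactly $(k+1)^m$ of these boxes. Hence the vectors
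$$\xi_i=\big(\mathbf 1_R(U_i)-\mathbb P(U_i\in R)\big)_{R\in\mathcal R}$$
satisfy $|\xi_i|\le2(k+1)^{m/2}$. The corresponding Gaussian vector $G$ has the law of the rectangular increments of $\sqrt n\,B_F$ over the boxes $R\in\mathcal R$.

Let $x$ belong to the grid $(2^{-k}\mathbb Z\cap[0,1])^m$. By binary expansion, $(0,x]$ is a disjoint union of at most $(k+1)^m$ boxes of $\mathcal R$. Let $\theta_x\in\{0,1\}^{\mathcal R}$ indicate these boxes. Then
$$|\theta_x|\le(k+1)^{m/2},\qquad\langle\theta_x,S\rangle=n(F_n-F)(x),\qquad\langle\theta_x,G\rangle=\sqrt n\,B_F(x).$$

Apply (4) to the at most $(2n+1)^m$ vectors $(k+1)^{-m/2}\theta_x$. Extend the coupling of $(S,G)$ to the whole sample and the whole bridge, using regular conditional distributions. With probability at least $1-e^{-t}$,
$$\max_{x\text{ in the grid}}\big|n(F_n-F)(x)-\sqrt n\,B_F(x)\big|\le C_m(\log n)^m(t+\log n).$$

**Between grid points.** For $x\in[0,1]^m$, let $\bar x$ be $x$ rounded down to the grid. The set $(0,x]\setminus(0,\bar x]$ is covered by at most $m$ of the $m2^k$ coordinate slabs of width $2^{-k}$.

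The number of sample points in a slab is binomial with mean at most $1$. It therefore exceeds $y$ with probability at most $e^{e-1-y}$. By a union bound, with probability at least $1-e^{-t}$,
$$\sup_x\,n\big|(F_n-F)(x)-(F_n-F)(\bar x)\big|\le C_m(t+\log n).$$

Each grid cell has side at most $1/n$, and the increments of $\sqrt n\,B_F$ have variance at most $n\|x-y\|_1$. By Dudley's entropy bound, the supremum of $\sqrt n\,|B_F(x)-B_F(\bar x)|$ over one cell has mean at most $C_m$. Gaussian concentration and a union bound over the cells give, with probability at least $1-e^{-t}$,
$$\sup_x\sqrt n\,|B_F(x)-B_F(\bar x)|\le C_m\sqrt{t+\log n}.$$

Use the three estimates with $t+\log3$ in place of $t$, add them, and divide by $\sqrt n$. ∎
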